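\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\def\nin{\noindent}
\def\ms{\medskip}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\PP{{\mathbf P}}
\def\g{{\mathfrak g}}
\def\Nc{{\mathcal N}}
\def\Oc{{\mathcal O}}
\def\G{\Gamma}
\def\D{\Delta}
\def\Xb{\overline{X}}
\def\Dc{\check{D}}
\def\Gr{{\rm Gr}}
\def\gr{{\rm gr}\,}
\def\Ad{{\rm Ad}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\q{\quad}

\begin{document}
\title{Partial compactification of period spaces without slits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We embed the quotient of any period domain by a neat group of integral
automorphisms in a canonical Hausdorff complex manifold, as the
complement of a divisor with normal crossings. Every period map on a
punctured disk extends holomorphically to this manifold. In any number
of variables, every period map extends in codimension one and its graph
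has analytic closure. No fan has to be chosen. We also show that the
logarithmic manifolds of Kato and Usui are dominated by Hausdorff
complex spaces, to which their period maps lift meromorphically.
\end{abstract}
\maketitle

\section*{Introduction}

\nin
Let $D$ be the period domain of polarized Hodge structures of weight
$w$ and given Hodge numbers on a lattice $(V_{\Z},Q)$, and let $\Dc$ be
its compact dual. Let $G={\rm Aut}(V_{\Q},Q)$, with Lie algebra $\g$.
For a neat subgroup $\G\subset G_{\Z}$ set
$$X=\G\backslash D.$$
A period map is a horizontal holomorphic map from a complex manifold
to $X$. Griffiths ([Gr], Section~9) asked for a partial
compactification of $X$ to which period maps extend, and in which their
images have analytic closure.

If $D$ is Hermitian and $\G$ is arithmetic, one has the spaces of [BB]
and [AMRT]. Beyond this case, Cattani and Kaplan [CK] gave a
topological construction in weight two, and Usui [Us] obtained complex
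structures for the mildest degenerations. Kato and Usui [KU] attached
to each suitable fan $\Sigma$ a space $\G\backslash D_{\Sigma}$ of
nilpotent orbits. In general it is not a complex space, nor even
locally compact: it contains only a proper analytic subset of each
boundary divisor, the rest being a slit. Moreover, complete fans need
not exist, see [Wa], [De]. The recent completions in [BFMT] and [DT]
are complex spaces, but they complete the image of one period map, or
its Stein factorization, and do not contain $X$. To our knowledge it
has remained open whether there is a Hausdorff complex space containing
$X$ to which all period maps extend, even in one variable. We construct
one.

Let $\Nc$ be the set of nonzero nilpotent $N\in\g_{\Q}$ such that
$e^N$ generates $\G\cap e^{\Q N}$. For $N\in\Nc$ set
$$D_N=\{F\in\Dc\mid NF^p\subset F^{p-1}\ \hbox{for all}\ p,\q
e^{zN}F\in D\ \hbox{for}\ \Im z\gg 0\}.$$
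This is a locally closed submanifold of $\Dc$. By a nilpotent orbit we
mean a pair $(N,e^{\C N}F)$ with $F\in D_N$.

\ms\nin
{\bf Theorem~1.} {\it There is a canonical complex manifold $\Xb$,
Hausdorff and second countable, containing $X$ as the complement of a
divisor with normal crossings $\partial X$, with the following
properties.

{\rm (i)} Every period map $\Phi:\D^*\to X$ extends to a holomorphic
map $\D\to\Xb$.

{\rm (ii)} There is a surjection from $\partial X$ to the set of
$\G$-classes of nilpotent orbits. If $\Phi$ has nontrivial monodromy,
it sends $\Phi(0)$ to the nilpotent orbit of $\Phi$.

{\rm (iii)} Let $c$ be the codimension of $D_N$ in $\Dc$ at $F$. The
fiber over $(N,e^{\C N}F)$ is a point if $c=0$. If $c>0$, it consists
of $\PP^c$ followed by an infinite chain of $\PP^1$-bundles over
$\PP^{c-1}$.}

\ms
The same manifold serves for period maps in several variables. We call
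a map meromorphic if the closure of its graph is analytic and proper
over the source.

\ms\nin
{\bf Theorem~2.} {\it Let $B$ be a complex manifold, $A\subset B$ a
nowhere dense closed analytic subset, and $\Phi:B\setminus A\to X$ any
period map.

{\rm (i)} The closure of the graph of $\Phi$ is an analytic subset of
$B\times\Xb$.

{\rm (ii)} The map $\Phi$ is meromorphic near every point where $A$ is
a divisor with normal crossings whose monodromy logarithms lie on one
ray. In particular, $\Phi$ extends holomorphically to $\Xb$ at the
general point of every divisor contained in $A$.}

\ms
Part (i) is the counterpart for period maps of the theorem of Schnell
on graphs of normal functions ([Sn], Theorem~C). Taking $B$ compact and
applying Remmert's theorem to the projection $B\times\Xb\to\Xb$, we get

\ms\nin
{\bf Corollary.} {\it The image of every period map on a smooth
quasi-projective variety has analytic closure in $\Xb$.}

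\ms
Let $\Xi$ be the fan formed by $0$ and the rays spanned by the elements
of $\Nc$. Theorem~1(ii) gives a surjection
$\Xb\to\G\backslash D_{\Xi}$.

\ms\nin
{\bf Theorem~3.} {\it {\rm (i)} The topology of Kato and Usui on
$\G\backslash D_{\Xi}$ is the quotient topology of $\Xb$.

{\rm (ii)} Let $\Sigma$ be a weak fan strongly compatible with $\G$.
There is a canonical Hausdorff normal complex space $\Xb_{\Sigma}$,
containing $X$ as the complement of a nowhere dense analytic subset,
with a continuous map to $\G\backslash D_{\Sigma}$ extending the
identity. Every period map which extends to a morphism
$B\to\G\backslash D_{\Sigma}$ is meromorphic from $B$ to
$\Xb_{\Sigma}$.}

\ms
Deng and Robles [DR] construct such a weak fan for any period map on a
quasi-projective surface with neat monodromy group $\G$. So in that
case the image has compact analytic closure in a complex space
containing $X$.

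For example, take Hodge numbers $(1,1,1,1)$ and $N$ of rank one. Then
$c=1$. In local coordinates $q,s,u_1,u_2$, the space of Kato and Usui
lies in
$$\{q\ne 0\}\cup\{q=s=0\}.$$
In $\Xb$ the locus $q=s=0$ is replaced by a chain of divisors
$P_1,P_2,\dots$, where $q$ vanishes to order $k$ and $s$ to order $1$
along $P_k$. Every $P_k$ is met by a period map, and the noncompactness
of the fibers in Theorem~1(iii) cannot be avoided, see (3.1--2).

We do not claim that the closure in Theorem~2(i) is always proper over
$B$. It is not, see (3.3). Whether one complex space can make all
period maps meromorphic at once is not decided here.

Our basic operation is to blow up a submanifold of a divisor and to
delete the strict transform of the divisor. This is the dilatation of
[BLR], 3.2. Saito and Schnell [SS] showed that one such step makes the
Zucker extension of a given family of intermediate Jacobians over a
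disk Hausdorff. Here infinitely many steps are needed, and the result
is an analogue of the tubes of Berthelot [Be]. The separation property
(2.2) corresponds to the Hausdorff theorem of [KU] for rays. We prove
it directly by reduction theory, since the same estimates, combined
with [BKT], give Theorem~2.

Section~1 contains the local construction and the estimates for the
Hodge metric. The three theorems are proved in Section~2. Section~3
discusses how far they can be improved.

\section{Preliminaries}

\nin
{\bf 1.1.~Tubes.}
Let $M$ be a complex manifold, $E\subset M$ a smooth divisor, and
$Z\subset E$ a closed submanifold of codimension $c$ in $E$. Put
$(M_0,E_0,Z_0)=(M,E,Z)$. For $k\ge 1$, let $M_k$ be the blow-up of
$M_{k-1}$ along $Z_{k-1}$, with exceptional divisor $P_k$. Let $E_k$ be
the strict transform of $E_{k-1}$, and $Z_k=E_k\cap P_k$. Since
$Z_k\subset E_k$, the manifold $M_k\setminus E_k$ is open in
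$M_{k+1}\setminus E_{k+1}$. Define the {\it tube}
$$T=\hbox{$\bigcup$}_k\,(M_k\setminus E_k).$$
It is a Hausdorff, second countable complex manifold over $M$. It
contains $M\setminus E$ as the complement of a divisor with normal
crossings $\partial T$, which is formed by the strict transforms of the
$P_k$ and lies over $Z$. If $c=0$, then $T=M$. If $c>0$, then $P_1$ is
a $\PP^c$-bundle over $Z$, each $Z_k$ $(k\ge 1)$ is a
$\PP^{c-1}$-bundle over $Z$, and $P_{k+1}$ is a $\PP^1$-bundle over
$Z_k$. Local isomorphisms of triples $(M,E,Z)$ lift uniquely to the
tubes.

Take local coordinates $q$, $s=(s_1,\dots,s_c)$, $u$ with $E=\{q=0\}$
and $Z=\{q=s=0\}$. Then $M_k$ is covered by charts with coordinates
$$(q,\,s/q,\,u),\q(q/s_i^j,\,s_i^{j+1}/q,\,s_l/s_i,\,u),\q
(s_i,\,q/s_i^k,\,s_l/s_i,\,u),$$
where $1\le j<k$ and $l\ne i$. The divisor $E_k$ meets only the charts
of the last kind, where it is given by $q/s_i^k=0$. So $|s|^k/|q|$
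extends to a continuous map $M_k\to[0,\infty]$ which is infinite
exactly on $E_k$. As $M_k\to M$ is proper, a sequence in $M\setminus E$
converging to a point of $E$ is relatively compact in $T$ if and only
if it satisfies
$$|s|^k\le C|q|\q\hbox{for some}\ k,\,C.\leqno(1.1.1)$$

Let $f:B\to M$ be a holomorphic map from a complex space, with
$f^{-1}(E)=f^{-1}(Z)$ as sets. By the Nullstellensatz, (1.1.1) holds
locally on $B$. Assume that $B$ is a manifold and $f^{-1}(E)$ is
nowhere dense. Then, locally on $B$, the meromorphic lift of $f$ to
$M_k$ avoids $E_k$ for large $k$. Hence
$$\hbox{$f$ lifts to a meromorphic map from $B$ to $T$.}
\leqno(1.1.2)$$
The lift is holomorphic outside an analytic subset of codimension at
least two.

\ms\nin
{\bf 1.2.~Nilpotent orbits.}
Let $N\in\Nc$, and let $W$ be its monodromy filtration centered at $0$.
By [Sm], 6.16 and [CKS], Section~3, we have $F\in D_N$ if and only if
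$(W,F)$ is a mixed Hodge structure polarized by $N$, where $\Gr^W_k$
has weight $w+k$. If this structure is split over $\R$, then
$e^{iN}F\in D$. For $F\in D_N$ there is an induced mixed Hodge
structure on $\g$, in which $N$ has type $(-1,-1)$.

Let $H_N\subset\Dc$ be the analytic subspace defined by
$N\in F^{-1}\g$. Its Zariski tangent space at $F\in D_N$ is
$$\{\xi\in\g_{\C}\mid[N,\xi]\in F^{-1}\g\}/F^0\g
=({\rm Ker}\,{\rm ad}\,N+F^0\g)/F^0\g,$$
because morphisms of mixed Hodge structures are strict [Dl]. The right
side is the tangent space to the orbit of $F$ under the centralizer of
$N$ in $G_{\C}$, and this orbit lies in $H_N$. So $H_N$ is smooth at
$F$ and agrees near $F$ with the orbit. The centralizer preserves $W$,
the primitive parts and their polarizing forms, and positivity is an
open condition. Consequently $D_N$ is a manifold, it is open in $H_N$,
and
$$\hbox{$\dim(F^p\cap W_k)$ is locally constant on $D_N$,}
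\leqno(1.2.1)$$
both in $V_{\C}$ and in $\g_{\C}$.

\ms\nin
{\bf 1.3.~Period maps and reduced forms.}
Let $\Phi$ be a period map on $(\D^*)^n$. Since $\G$ is neat, its
monodromies are unipotent. Let $N_1,\dots,N_n$ be their logarithms, and
write $t_j=e^{2\pi iz_j}$. The nilpotent orbit theorem ([Sm], 4.12)
says that a lift of $\Phi$ has the form
$$\widetilde{\Phi}(z)=\exp\bigl(\hbox{$\sum$}_j\,z_jN_j\bigr)\Psi(t),
\leqno(1.3.1)$$
where $\Psi:\D^n\to\Dc$ is holomorphic, $N_j\in F^{-1}\g$ for
$F=\Psi(t)$ whenever $t_j=0$, and $\exp(\sum z_jN_j)\Psi(0)\in D$ when
all $\Im z_j$ are large.

For $x\in D$, let $b_x$ be the Hodge inner product on $V_{\R}$. We have
$b_{gx}(gv,gv')=b_x(v,v')$ for $g\in G_{\R}$. Let $e=(e_i)$ be an
ordered basis of $V_{\Q}$. An inner product $b$, with matrix
$b_{ij}=b(e_i,e_j)$, is called $(e,C)$-{\it reduced} if
$$|b_{ij}|\le Cb_{ii}\ \ \hbox{for all}\ i,j,\q
b_{ii}\le Cb_{jj}\ \ \hbox{for}\ i<j,\q
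\hbox{$\prod$}_i\,b_{ii}\le C\det(b_{ij}).$$
We use the following two theorems.

\ms\nin
(1.3.2) (Siegel, see [Bo], 4.6.) Given $e,e',C$, only finitely many
elements of ${\rm GL}(V_{\Z})$ carry some $(e,C)$-reduced form to an
$(e',C)$-reduced form.

\ms\nin
(1.3.3) ([BKT], Theorem~1.5 and its proof in Section~4.) There are
finitely many bases $e$ and a constant $C$ such that
$b_{\widetilde{\Phi}(z)}$ is $(e,C)$-reduced for one of them, whenever
$0\le\Re z_j\le 1$ and $|t_j|\le 1/2$ for all $j$.

\ms\nin
{\bf 1.4.~Tame sequences.}
A sequence $x_n=e^{iy_nN}F_n$ in $\Dc$ will be called {\it tame} of
type $(N,F)$ if
$$y_n\to+\infty,\q F_n\to F\in D_N,\q
{\rm dist}(F_n,F_n^{\circ})=O(e^{-\varepsilon y_n})$$
for some $F_n^{\circ}\in D_N$ and some $\varepsilon>0$. Distances are
taken in a fixed Riemannian metric on $\Dc$. A quantity is
{\it negligible} if it is $O(y_n^{-m})$ for every $m$. If two
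filtrations are at negligible distance, they differ by $e^{\xi_n}$ with
$\xi_n\in\g_{\C}$ negligible. So they remain at negligible distance
after applying $g_n\in G_{\C}$, provided that $g_n^{\pm1}$ grow at most
polynomially in $y_n$.

Choose a Jacobson--Morozov element $h\in\g_{\Q}$, with $[h,N]=-2N$, and
a basis $e$ of $V_{\Q}$ with $he_i=k_ie_i$ and $k_1\le k_2\le\cdots$.
Then $W_k$ is spanned by the $e_i$ with $k_i\le k$, and $k_1<0$.

\ms\nin
{\bf Lemma~1.5.} {\it Let $x_n$ be tame of type $(N,F)$. For large $n$
we have $x_n\in D$, and $b_{x_n}$ is $(e,C)$-reduced with $C$
independent of $n$. Moreover,}
$$b_{x_n}(v,v)\asymp y_n^k\q\hbox{for each real}\
v\in W_k\setminus W_{k-1}.\leqno(1.5.1)$$

\ms\nin
{\it Proof.} Let $F'$ vary in a small neighborhood of $F$ in $D_N$. Put
$\rho=y^{-1/2}$ and
$$x(\rho,F')=y^{h/2}e^{iyN}F'=e^{iN}y^{h/2}F'.$$
By (1.2.1) there is a basis of $V_{\C}$, holomorphic in $F'$, which is
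adapted to both $F'$ and $W$. For $v\in W_k$, the vector
$\rho^ky^{h/2}v$ is a polynomial in $\rho$, and its constant term is
the component of $v$ of weight $k$. Hence $y^{h/2}F'$ is analytic in
$(\rho,F')$ near $\rho=0$. Its value at $\rho=0$ is the filtration
induced by $F'$ on $\Gr^WV_{\C}$, which we identify with $V_{\C}$ using
$h$. This is a polarized mixed Hodge structure split over $\R$. So
$x(\rho,F')\in D$ near $(0,F)$. The functions
$c_{ij}(\rho,F')=b_{x(\rho,F')}(e_i,e_j)$ are real analytic there, form
a positive definite matrix, and satisfy
$$b_{e^{iyN}F'}(e_i,e_j)=y^{(k_i+k_j)/2}c_{ij}(\rho,F').
\leqno(1.5.2)$$

We claim that, uniformly in $F'$,
$$c_{ij}(\rho,F')=O(\rho^{|k_i-k_j|}).\leqno(1.5.3)$$
This asserts that certain Taylor coefficients in $\rho$ vanish, so we
may fix $F'$. The ${\rm SL}_2$-orbit theorem ([Sm], 5.13, [CKS], 3.25)
gives $e^{iyN}F'=g(y)e^{iyN}\widehat{F}$, where $\widehat{F}\in D_N$ is
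split over $\R$, $g(y)\in G_{\R}$, and there is a convergent expansion
$$g(y)^{-1}=\hbox{$\sum$}_{m\ge 0}\,f_my^{-m}\q\hbox{with}\q
f_mW_k\subset W_{k+m}.$$
The splitting of $W$ defined by $\widehat{F}$ is orthogonal for the
Hodge inner product at $e^{iyN}\widehat{F}$, and on the summand of
weight $l$ this product is $y^l$ times a fixed one. The component of
weight $l$ of $g(y)^{-1}e_i$ is $O(y^{-\max(0,\,l-k_i)})$. So the left
side of (1.5.2) is $O(y^{\min(k_i,k_j)})$, which proves (1.5.3).

Finally, $y_n^{h/2}x_n$ is at negligible distance from
$x(y_n^{-1/2},F_n^{\circ})$. Hence $x_n\in D$ for large $n$, and
(1.5.2) holds for $x_n$ after a negligible change of the $c_{ij}$. All
the assertions follow from this and (1.5.3).

\section{Proof of the main theorems}

\nin
{\bf 2.1.~Construction.}
Let $N\in\Nc$ and $F\in D_N$. Since $N\notin F^0\g$, the vector field
defined by $N$ on $\Dc$ is nonzero at $F$. Choose a small smooth
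hypersurface $S\subset\Dc$ through $F$, transversal to this vector
field. As $D_N$ is invariant under the flow, we may assume that
$S\cap D_N$ is a closed submanifold of $S$. Let $T$ be the tube of
$$M=\C\times S,\q E=\{0\}\times S,\q Z=\{0\}\times(S\cap D_N).$$
For $p=(q,F_1)\in M\setminus E$ put
$$\ell(p)=e^{zN}F_1\in\Dc,\q\hbox{where}\ q=e^{2\pi iz},\
0\le\Re z<1.$$
If $p_n\in M\setminus E$ converges to a point of $\partial T$, then by
(1.1.1) every subsequence of $\ell(p_n)$ has a tame subsequence. Here
the factors $e^{(\Re z_n)N}$ are absorbed in the filtrations. Arguing
by contradiction, we deduce from Lemma~1.5:

\ms\nin
(2.1.1) Every point of $\partial T$ has a neighborhood $U$ such that
$\ell(U\setminus\partial T)\subset D$, and the forms $b_{\ell(p)}$ for
$p\in U\setminus\partial T$ are $(e,C)$-reduced with a common $C$.

\ms
In particular $T^+=\partial T\cup\ell^{-1}(D)$ is open in $T$. By
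transversality, $\ell$ induces a local isomorphism
$$\varphi:T^+\setminus\partial T\to X.$$

Let $N',S',T',\varphi'$ be a second set of such data. Suppose that
$F\in S\cap D_N$, $F'\in S'\cap D_{N'}$, $\gamma\in\G$ and $a\in\C$
satisfy
$$N'=\Ad(\gamma)N,\q F'=e^{aN'}\gamma F.\leqno(2.1.2)$$
By the implicit function theorem there is a unique holomorphic germ
$\alpha$ on $(S,F)$ with $\alpha(F)=a$ and
$e^{\alpha(F_1)N'}\gamma F_1\in S'$. Then
$$\iota(q,F_1)=\bigl(qe^{-2\pi i\alpha(F_1)},\,
e^{\alpha(F_1)N'}\gamma F_1\bigr)\leqno(2.1.3)$$
is a local isomorphism from $(M,E,Z)$ to $(M',E',Z')$. It lifts to the
tubes, and $\varphi'\circ\iota=\varphi$. The next proposition will show
that there are no other identifications near the boundary.

\ms\nin
{\bf Proposition~2.2.} {\it Let
$x_n=e^{iy_nN}F_n=e^{iy'_nN'}F'_n$ be tame both of type $(N,F)$ and of
type $(N',F')$. Then $N=N'$, and $y_n-y'_n$ is bounded.}

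\ms\nin
{\it Proof.} We first show that the monodromy filtrations $W$ and $W'$
agree. For a nonzero real vector $v$, let $k(v)$ and $k'(v)$ be its
weights. By (1.5.1) we have $y_n^{k(v)}\asymp(y'_n)^{k'(v)}$. Since
$k(v)\ne 0$ for some $v$, there is $\kappa>0$ with
$y'_n\asymp y_n^{\kappa}$ and $k=\kappa k'$. So $W$ and $W'$ consist of
the same subspaces, and the two notions of negligibility coincide. Set
$$u_n=e^{-iy_nN}e^{iy'_nN'},\q L_n=u_nF'^{\circ}_n.$$
As $u_nF'_n=F_n$, the filtration $L_n$ is at negligible distance from
$F_n^{\circ}$, and tends to $F$. Since $u_n$ preserves each $W_k$,
(1.2.1) and semicontinuity give, for large $n$,
$$\dim(F'^p\cap W_k)=\dim(L_n^p\cap W_k)\le\dim(F^p\cap W_k).
\leqno(2.2.1)$$
By symmetry equality holds. Thus $F$ and $F'$ induce Hodge structures
with the same numbers $\dim\Gr_F^p$ on each graded piece. These numbers
determine the weight. So $W=W'$.

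Next we compare $N$ and $N'$ on $\Gr^W$. By a splitting for a
filtration $L$ we mean an isomorphism $\Gr^WV_{\C}\to V_{\C}$ which
splits $W$ and carries the induced filtration $\gr L$ to $L$. By
(1.2.1) and the equality in (2.2.1), there are convergent sequences of
splittings $\sigma_n$ for $L_n$ and $\sigma'_n$ for $F'^{\circ}_n$.
Since $u_n-1$ lowers $W$ by two, we have $\gr L_n=\gr F'^{\circ}_n$.
This graded filtration is preserved by
$$\sigma_n^{-1}u_n\sigma'_n=\sigma_n^{-1}\sigma'_n+
\sigma_n^{-1}(u_n-1)\sigma'_n,$$
and hence by each homogeneous component of this operator. The component
of degree $-2$ is
$$i(y'_n\,\gr N'-y_n\,\gr N)+O(1).$$
The endomorphisms of $\Gr^WV$ of degree $-2$ carry real Hodge
structures of weight $-2$, defined by $\gr L_n$, which converge to the
one defined by $\gr F$. In the limit, $F^0$ contains no nonzero real
vector. Therefore
$$y'_n\,\gr N'-y_n\,\gr N\q\hbox{is bounded.}\leqno(2.2.2)$$
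In particular $\gr N'=r\,\gr N$ for a positive rational number $r$.

Finally, set $R=N'-rN\in W_{-3}\g_{\Q}$. Assume that
$R\in W_k\g\setminus W_{k-1}\g$ for some $k\le-3$. The operator
$\Ad(e^{-iy_nN})N'$ lies in $F^{-1}\g$ for the filtration $L_n$, and
$N$ lies in $F^{-1}\g$ for $F_n^{\circ}$. So
$R_n=\Ad(e^{-iy_nN})R$ is at negligible distance from $F^{-1}\g$ taken
for $F_n^{\circ}$. As $R_n\in W_k\g$, it is by (1.2.1) at negligible
distance from $F^{-1}\g\cap W_k\g$. But $R_n$ and $R$ have the same
class in $\Gr^W_k\g$. In the limit, this real class lies in
$F^{-1}\cap\overline{F}{}^{-1}$, which is zero in weight $k\le-3$. This
is a contradiction. So $N'=rN$, and $r=1$ by the definition of $\Nc$.
The last assertion now follows from (2.2.2).

\ms\nin
{\bf Lemma~2.3.} {\it If {\rm (2.1.2)} holds with $N'=N$, $S'=S$ and
$F'=F$, then $\iota$ is the identity.}

\ms\nin
{\it Proof.} The element $\gamma$ acts on each $\Gr^W_k$ preserving a
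lattice and a polarized Hodge structure. So it acts with finite order,
hence trivially since $\G$ is neat. Thus
$\log\gamma\in W_{-1}\g_{\Q}$, and it commutes with $N$. The unipotent
element $e^{aN}\gamma$ fixes $F$, so that
$$\xi=aN+\log\gamma\in F^0\g\cap W_{-1}\g,\q
\xi-\overline{\xi}\in\C N.$$
Assume that $\xi\in W_k\g\setminus W_{k-1}\g$, where $k\le-1$. In
$\Gr^W_k\g$, the Hodge types $(p,q)$ of $\xi$ have $p\ge 0>q$, those of
$\overline{\xi}$ have $q\ge 0>p$, and $\xi-\overline{\xi}$ is zero or
of type $(-1,-1)$. This is impossible. Hence $\xi=0$ and
$\gamma=e^{-aN}$. Then $a\in\Z$ and $\alpha$ is constant, and the
assertion follows from (2.1.3).

\ms\nin
{\bf 2.4.~Proof of Theorem~1.}
Let $p_n\in T^+\setminus\partial T$ converge to $p\in\partial T$. By
(1.5.1) the length of $e_1$ at $\ell(p_n)$ tends to zero. Over a
compact subset of $X$, the lengths of the nonzero vectors of $V_{\Z}$
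are bounded below. So
$$\hbox{$\varphi(p_n)$ has no limit point in $X$.}\leqno(2.4.1)$$

Suppose also that $p'_n\in T'^+\setminus\partial T'$ converges to
$p'\in\partial T'$, and that $\varphi(p_n)=\varphi'(p'_n)$. Write
$p_n=(e^{2\pi iz_n},F_n)$ and $p'_n=(e^{2\pi iz'_n},F'_n)$ with real
parts in $[0,1)$. We have $\ell(p'_n)=\gamma_n\ell(p_n)$ with
$\gamma_n\in\G$. By (2.1.1) and (1.3.2) we may assume, passing to a
subsequence, that $\gamma_n=\gamma$ and that both sequences are tame.
Proposition~2.2, applied to $\gamma\ell(p_n)$, shows that
$N'=\Ad(\gamma)N$ and that $a_n=z_n-z'_n$ is bounded. We may assume
$a_n\to a$. Since $F'_n=e^{a_nN'}\gamma F_n$, the limits satisfy
(2.1.2), and $a_n=\alpha(F_n)$ for large $n$. Thus
$$p'_n=\iota(p_n)\ \ \hbox{along a subsequence, and}\ \ p'=\iota(p).
\leqno(2.4.2)$$

Apply this with $T'=T$ and $p'=p$. By Lemma~2.3, each
$p\in\partial T$ has an open neighborhood $U\subset T^+$ such that
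$\varphi$ is injective on $U\setminus\partial T$. Consider all such
open sets $U$, for all $N$ and $S$. For two of them, let
$R\subset U\times U'$ be the closure of the graph of
$\varphi'^{-1}\circ\varphi$. By (2.4.1), a point of $R$ outside this
graph is a pair $(p,p')$ of boundary points. By (2.4.2), some $\iota$
maps a neighborhood of $p$ isomorphically onto a neighborhood of $p'$.
It agrees with $\varphi'^{-1}\circ\varphi$ off the boundary, since
$\varphi'$ is injective. Hence $R$ is the graph of an isomorphism
between open subsets of $U$ and $U'$. These isomorphisms satisfy the
cocycle condition, because they do so on dense open subsets.

Let $\Xb$ be the complex manifold obtained by gluing $X$ and all the
$U$ by these isomorphisms and by the maps $\varphi$. The graphs of the
gluing maps are closed in $U\times U'$ by definition, and in
$U\times X$ by (2.4.1). So $\Xb$ is Hausdorff. No choice has been made,
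$\partial X$ is a divisor with normal crossings, and each $\varphi$
extends to a local isomorphism $T^+\to\Xb$.

By (2.4.2), two boundary points have the same image in $\Xb$ if and
only if they correspond under some $\iota$. It follows that countably
many $T^+$ suffice to cover $\partial X$, since $\Nc$ is countable and
each $D_N$ is covered by countably many sets $e^{\C N}S$. So $\Xb$ is
second countable. It follows also that we get a well-defined surjection
by sending a point over $(0,F)\in Z$ to the class of $(N,e^{\C N}F)$.
By Lemma~2.3 its fibers are the fibers of $\partial T\to Z$, which were
described in (1.1). This proves (iii).

Now let $\Phi$ be as in (1.3.1), with $N_j=m_jN$ for some $N\in\Nc$ and
integers $m_j\ge 0$, not all zero. Then $\Psi(0)\in D_N$. Choose $S$
through $\Psi(0)$, and write $\Psi=e^{\beta N}\Psi_1$ near the origin,
where $\beta$ is a holomorphic function and $\Psi_1$ has values in $S$.
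Define
$$f(t)=\bigl(e^{2\pi i\beta(t)}\,\hbox{$\prod$}_j\,t_j^{m_j},\,
\Psi_1(t)\bigr)\in M.$$
Then $\Phi=\varphi\circ f$. If $f(t)\in E$, then $t_j=0$ for some $j$
with $m_j>0$, and so $\Psi_1(t)\in H_N$. As $D_N$ is open in $H_N$, we
get $f^{-1}(E)=f^{-1}(Z)$ near the origin. By (1.1.2),
$$\hbox{$\Phi$ is meromorphic near $0$ as a map to $\Xb$.}
\leqno(2.4.3)$$
If instead all $N_j$ vanish, then $\Psi(0)\in D$, and $\Phi$ extends to
a map to $X$. For $n=1$ these are the only two cases, and meromorphic
maps are holomorphic. This gives (i) and the rest of (ii).

\ms\nin
{\bf 2.5.~Proof of Theorem~2.}
Part (ii) follows from (2.4.3). Part (i) is local on $B$. If $B'\to B$
is a proper modification, the closure of the graph in $B\times\Xb$ is
the image of the closure in $B'\times\Xb$ under a proper map. So, by
resolution of singularities and Remmert's theorem, we may assume that
$B=\D^n$ and $B\setminus A=(\D^*)^n$. It is enough to work near a point
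$(0,p)\in B\times\Xb$.

Let $B_0=\{|t_j|<1/2\}$, and let $U$ be a small coordinate ball around
$p$. If $p\in\partial X$, we take $U$ relatively compact in a chart
satisfying (2.1.1). If $p\in X$, let $\ell$ denote a holomorphic
section of $D\to X$ defined near $\overline{U}$. In both cases the
forms $b_{\ell(x)}$ for $x\in U\cap X$ are $(e,C)$-reduced for fixed
$e$ and $C$. Let $\Lambda$ be the intersection of the graph with
$(B_0\setminus A)\times(U\cap X)$. It is a closed complex submanifold
of dimension $n$ in the complement of a divisor of $B_0\times U$.

Let $z(t)$ be the branch of $(\log t_j/2\pi i)_j$ with real parts in
$[0,1)$. Then
$$\Lambda=\hbox{$\bigcup$}_{\gamma\in\G}\,
\{(t,x)\mid\widetilde{\Phi}(z(t))=\gamma\,\ell(x)\}.$$
By (1.3.2) and (1.3.3), only finitely many terms are nonempty. By
(1.3.1) and the definition of $\ell$, each term is defined using
logarithms, algebraic operations, and restrictions of analytic maps to
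relatively compact balls and polydisks. So $\Lambda$ is definable in
the structure $\R_{\rm an,exp}$, which is o-minimal by [DM].

We conclude by a known removal of singularities argument, compare [PS].
By o-minimality, the finite fibers of the coordinate projections
$\Lambda\to\C^n$ have bounded cardinality. As $\Lambda$ is bounded,
Wirtinger's formula shows that it has finite volume. By Bishop's
theorem [Bi], a pure-dimensional analytic set of finite volume in the
complement of an analytic subset has analytic closure. This proves (i).

\ms\nin
{\bf 2.6.~Proof of Theorem~3.}
We recall a definition from [KU], 3.1. Let $Y_0$ be a subset of a
complex space $Y$. A subset of $Y_0$ is open in the
{\it strong topology} if its inverse image is open under every
holomorphic map from a complex space to $Y$ with image in $Y_0$.

(i) By definition, $\G\backslash D_{\Xi}$ has the finest topology
making continuous the natural maps from $X$ and from the sets
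$$Y_N=\{(e^{2\pi iz},F)\mid e^{zN}F\in D\}\cup(\{0\}\times D_N)
\subset\C\times\Dc,$$
taken with the strong topology. The maps $T^+\to Y_N$ are holomorphic.
So $\Xb\to\G\backslash D_{\Xi}$ is continuous.

Conversely, let $O\subset\G\backslash D_{\Xi}$ have open inverse image
in $\Xb$. Let $f:B\to Y_N$ be holomorphic, and let $b_n\to b$ in $B$,
where $b$ maps into $O$. It is enough to show that some $b_n$ maps into
$O$. This is clear if the first coordinate of $f(b)$ is nonzero.
Otherwise, moving along the flow of $N$ as at the end of (2.4), we may
assume that $f$ has values in a chart $M$. By (1.1.1), the points
$f(b_n)\notin E$ lie in a compact subset of $T$. The points
$f(b_n)\in E$ lie in $Z$. We lift them to the strict transform of
$\{s=0\}$, which is contained in $M_1\setminus E_1$ and is isomorphic
to $\{s=0\}$. So the $f(b_n)$ have lifts to $T^+$ with a limit point
over $f(b)$. This limit point belongs to the inverse image of $O$,
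which is open, and the assertion follows.

(ii) By [KU], Theorem~A, extended to weak fans in [KNU], the space
$\G\backslash D_{\Sigma}$ is a Hausdorff logarithmic manifold. By
[KU], 3.5 this means the following. Locally it is isomorphic, as a
logarithmic ringed space, to an open subset of
$$Y_0=\{y\in Y\mid({\rm Res}_{E_i}\,\omega_l)(y)=0\ \
\hbox{for all $l$ and all $i$ with $y\in E_i$}\}.$$
Here $Y$ is open in a normal toric variety, the $E_i$ are its boundary
divisors, and the $\omega_l$ are finitely many logarithmic $1$-forms.
The set $Y_0$ has the strong topology and the inverse images of the
structure sheaf and the logarithmic structure of $Y$.

Let $J_i\subset\Oc_Y$ be the ideal of $E_i$, and $I_i$ the ideal of the
closure of the constructible set $Y_0\cap E_i$. Let $Y^{(k)}$ be the
normalized blow-up of $Y$ along
$$\hbox{$\prod$}_i\,\hbox{$\prod$}_{j=1}^k\,(J_i+I_i^j).$$
Let $T_k\subset Y^{(k)}$ be the open set where, for every $i$, the
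invertible ideal generated by $J_i+I_i^k$ is generated by $J_i$. On
$T_k$ the ideals $J_i+I_i^{k+1}$ are already invertible, so $T_k$ is
open in $T_{k+1}$. The union $T(Y)$ is a Hausdorff normal complex space
in which $Y\setminus\bigcup E_i$ is dense. If a point of $T_k$ lies
over $y\in E_i$, then $I_i$ vanishes at $y$, and hence so do the
residues along $E_i$. Thus $T(Y)$ maps into $Y_0$, and this map is
continuous for the strong topology.

The ideals $J_i$ and $I_i$ are determined by the logarithmic ringed
space $Y_0$. For the $J_i$ this is clear. A germ
$g\in\Oc_{Y,y}$, where $y\in Y_0$, belongs to $I_i$ if and only if it
vanishes on the intersection of $E_i$ with a strong neighborhood of
$y$. Indeed, if $g\notin I_i$, then curve selection gives a holomorphic
disk centered at $y$ whose punctured part lies in
$Y_0\cap E_i\cap\{g\ne 0\}$. This punctured disk meets every strong
neighborhood of $y$.

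The local rings of $Y_0$ are those of $Y$. So a change of charts is
induced, on a strong neighborhood of each point, by a local isomorphism
of the ambient spaces. By the preceding paragraph, this isomorphism
respects the ideals, and hence lifts to the spaces $T(Y)$. The lifts
are the identity on the dense subset $X$, so they satisfy the cocycle
condition. Gluing the inverse images of the charts, we get
$\Xb_{\Sigma}$ and a continuous map to $\G\backslash D_{\Sigma}$. Two
points with different images are separated because
$\G\backslash D_{\Sigma}$ is Hausdorff. Two points with the same image
are separated in one $T(Y)$.

An extended period map is locally a holomorphic map $B\to Y$ with image
in $Y_0$. By the Nullstellensatz we have locally
$I_i^k\Oc_B\subset J_i\Oc_B$ for some $k$ and all $i$. The same
inclusions hold on the graph of the meromorphic lift to $Y^{(k)}$, so
this graph lies over $T_k$. This proves (ii).

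\section{Remarks about optimality}

\nin
{\bf Remark~3.1.}
All the divisors $P_k$ may be needed. Let $w=3$, with Hodge numbers
$(1,1,1,1)$. Take a symplectic basis $a_0,a_1,b_0,b_1$ with
$Q(a_i,b_j)=\delta_{ij}$. Assume that $\G$ is arithmetic, and let
$N\in\Nc$ send $a_1$ to $\nu b_1$ with $\nu>0$, and kill the other
basis vectors. For $k\ge 1$ put $\mu=k\nu/2\pi i$ and
$$v(t)=a_0+ta_1-(i+\mu t^2/2)\,b_0+\mu(t\log t-t)\,b_1.$$
Then
$$v'(t)=a_1-\mu t\,b_0+\mu\log t\;b_1,\q Q(v,v')=0.$$
So $F^3=\langle v\rangle$, $F^2=\langle v,v'\rangle$, $F^1=v^{\perp}$
is horizontal, with monodromy $e^{kN}$. As $t\to 0$ we have
$$iQ(v,\overline{v})\to-2,\q iQ(v',\overline{v}{}')\to+\infty,\q
Q(v,\overline{v}{}')\to 0.$$
Hence we get a period map $\Phi_k$ on a small punctured disk. Its limit
filtration has $F^3=\langle a_0-ib_0\rangle$ and
$F^2=F^3+\langle a_1\rangle$, and does not depend on $k$.

Near this filtration, $D_N$ is defined by the vanishing of the
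$a_1$-coordinate $s$ of a generator of $F^3$. Along $\Phi_k$ the
functions $q$ and $s$ have orders $k$ and $1$. By the charts in (1.1),
$\Phi_k(0)$ lies on $P_k$ and on no other component of the chain.

\ms\nin
{\bf Remark~3.2.}
Noncompact fibers occur in any solution which retains the nilpotent
orbits. In the situation of (3.1), let $X'\supset X$ be a locally
compact space with a continuous map to $\G\backslash D_{\Xi}$ extending
the identity. Assume that every $\Phi_k$ has a limit $p_k\in X'$. The
$p_k$ lie in a single fiber, and we claim that this fiber is not
compact.

Otherwise some compact set $K\subset X'$ is a neighborhood of $p_k$ for
infinitely many $k$. Fix a metric on $\Xb$. For these $k$ choose
$x_k=\Phi_k(t_k)\in K\cap X$ at distance less than $1/k$ from
$\Phi_k(0)\in\Xb$. The index $k$ of $P_k$ is preserved by the maps
$\iota$, so it is locally bounded on $\partial X$. Hence the sequence
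$x_k$ has no limit point in $\Xb$. By Theorem~3(i), the $x_k$ form an
infinite closed discrete subset of $\G\backslash D_{\Xi}$. This is
impossible, since they lie in the image of $K$.

\ms\nin
{\bf Remark~3.3.}
The hypothesis on the monodromy in Theorem~2(ii) cannot be dropped.
Take the product of two Tate curves over $(\D^*)^2$, after a base
change putting its monodromy in a neat arithmetic subgroup of
${\rm Sp}_4(\Z)$. For the arc $t\mapsto(t,t^k)$, the monodromy ray is
spanned by the quadratic form ${\rm diag}(1,k)$. These rays are
pairwise inequivalent under $\G$. The class of the ray is locally
constant on $\partial X$, so the limits of the arcs have no
accumulation point in $\Xb$. Thus the closure of the graph has a
noncompact fiber over the origin. It still has the property that every
disk in $B$ not contained in $A$ lifts to it, by Theorem~1(i).

\ms\nin
{\bf Remark~3.4.}
If $\G\subset G_{\Z}$ is not neat, choose a neat normal subgroup $\G'$
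of finite index. Since the construction involves no choices, $\G/\G'$
acts on the manifold attached to $\G'$. The quotient is a Hausdorff
normal complex space containing $\G\backslash D$. Theorem~1(i) holds
for it, for locally liftable horizontal maps, as one sees after a
finite base change of the disk.

\end{document}
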